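\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{nb}[theo]{Remark}
\newtheorem*{lemmeA}{Lemma A.1}
\newtheorem*{lemmeB}{Lemma A.2}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\M{\mathcal M}
\def\G{\mathbf G}
\def\B{\mathbf B}
\def\d{\,\mathrm d}
\def\Cov{\operatorname{Cov}}

\title[Long-time tails for the Rayleigh gas]{Long-time tails, relaxation rate and Fick's coefficient for the Rayleigh gas at fixed density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a hard sphere moving by Newton's laws through an infinite three-dimensional ideal gas at equilibrium. In the Boltzmann--Grad limit its velocity obeys a linear Boltzmann equation and relaxes exponentially. We prove that the particle system does not. For a heavy sphere in a dilute gas, with mass and density fixed, $t^3\Cov(\varphi(V_0),\psi(V_t))$ converges as $t\to\infty$ to a constant times the product of two response coefficients. We compute these coefficients at low density and show that the limit is positive for the kinetic energy and zero for the velocity. The Green--Kubo coefficient is finite and converges to the Fick coefficient of the kinetic equation. The proof rests on an exact formula for the contribution of long recollisions and on an entropy production estimate for the mechanical dynamics.
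\end{abstract}

\maketitle

\section{Introduction}

A test particle in a rarefied host gas at equilibrium is usually described by the linear Boltzmann equation
\begin{equation}\label{evol}
\partial_tf+V\cdot\nabla_xf=\mathcal Q(f).
\end{equation}
For hard spheres, $\mathcal Q$ is the adjoint of
\begin{equation}\label{L}
\mathcal L\psi(V)=\frac1\pi\int_{\mathbb S^2\times\R^3}(q\cdot n)_+\M_1(v)\big[\psi(V-2\kappa(q\cdot n)n)-\psi(V)\big]\d n\d v .
\end{equation}
Here $q=V-v$, $\M_1$ is the standard Maxwellian, and $\kappa\in(0,1)$ contains the masses and the restitution coefficient. Lods, Mouhot and Toscani \cite{LMT} obtained an explicit spectral gap for this operator, hence an explicit exponential rate of relaxation, and derived Fick's law with a coefficient $\mathsf D_{\mathsf{hs}}$. One of their reasons for seeking explicit rates was that a kinetic model is only reliable on a limited time scale. This raises the question of how the underlying particle system relaxes when $t\to\infty$ at fixed density.

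We answer it for the \emph{Rayleigh gas}: a ball of radius $r$, mass $m$ and velocity $V_t$, colliding elastically with an ideal gas of unit masses and density $1/(\pi r^2)$. Its limit as $r\to0$ is \eqref{evol} with $\kappa=1/(1+m)$. We take $m$ large and $r$ small, \textbf{\textit{both fixed}}. The dynamics is deterministic and all recollisions are kept. Our results are the following.

\begin{enumerate}[(1)]
\item \textbf{\textit{Correlation functions have a long-time tail}}. For continuous $\varphi,\psi$ of at most quadratic growth,
\begin{equation}\label{tail}
\lim_{t\to\infty}t^3\Cov\big(\varphi(V_0),\psi(V_t)\big)=\frac{r^2}{\sqrt{8\pi}}\,a_r(\varphi)\,a_r(\psi),
\end{equation}
where $a_r(\psi)$ is the time-integrated response of $\psi$ to a collision with an atom at rest (Theorem \ref{main}).

\item \textbf{\textit{At low density the amplitude and the diffusivity are given by the kinetic equation}}. We compute the limit of $a_r$ as $r\to0$ and show that it is not zero for the kinetic energy (Proposition \ref{amplitude}). So the exponent in \eqref{tail} is exact, and \textbf{\textit{exponential relaxation fails at every small positive density}}. For the velocity the amplitude vanishes, the mean square displacement is $6\mathsf D_rt+O(1)$, and $\mathsf D_r\to\mathsf D_{\mathsf{hs}}$ (Corollary \ref{fick}).
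\end{enumerate}

Point (1) belongs to a family of effects discovered numerically by Alder and Wainwright \cite{AW}. They were explained by formal resummations of ring collisions, for fluids in \cite{DC} and for the Lorentz gas in \cite{EW}. A heuristic argument for a power law in the Rayleigh gas appears in \cite{Ku}. Algebraic decay is known rigorously for the solvable one-dimensional gas with equal masses \cite{Je}. It is also known for a macroscopic body in a collisionless Vlasov gas \cite{CMP,ACMP}, where recollisions are again the cause but the body has no thermal fluctuations. To our knowledge, \eqref{tail} is the first exact long-time tail for a tagged particle in a Newtonian gas at fixed density in dimension larger than one.

As for point (2), the results on the three-dimensional Rayleigh gas which we know concern limits of the parameters. The limit of large mass gives an Ornstein--Uhlenbeck process \cite{DGL}. The Boltzmann--Grad limit gives \eqref{evol}, see \cite{Sp,MST,NWL}, and has been justified in \cite{MS} up to times equal to a negative power of $r$. Related limits are taken in \cite{BGS} for a host gas of hard spheres and in \cite{BL} for a mean-field interaction. Here the limit $t\to\infty$ is taken first.

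The tail has a simple origin. An atom which touches the ball at two times a distance $t$ apart has its velocity in a set of volume of order $(r/t)^3$, close to $0$. To isolate this effect we compare the dynamics with a process which forgets its past beyond a time $K$ somewhat smaller than $t$. Their difference is given by an exact ring formula (Proposition \ref{ring}). To use it, we need the ball to relax from all but very rare pasts. The obstacle is a cage of atoms which would keep recolliding with it. We exclude cages by an \emph{entropy production} argument: fast atoms act as a weak noise, so the velocity of the ball can be resampled very often at little cost, and a ball treated in this way hardly moves while the cage disperses.

Several tools are borrowed. The separation of fast and slow atoms comes from \cite{DGL}, the control of a Dirichlet form by the initial entropy from \cite{GPV}, and monotone functionals of colliding particles from \cite{Va}. Approximation by processes of finite memory is classical for chains with complete connections, see \cite{BFG}. The change of measure in Lemma \ref{trans} is of Mermin--Wagner type.

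Section \ref{sec:pre} describes the model and two geometric estimates. Section \ref{sec:ent} contains the entropy argument, and Section \ref{sec:rel} deduces a rate of relaxation conditionally on the past. Points (1) and (2) are proved in Section \ref{sec:tail}. Two elementary lemmas are left to Appendix A.

\section{Preliminaries}\label{sec:pre}

\subsection{The model}
The atoms are points of unit mass which do not interact with each other. The ball has centre $X_t$ and radius $r\le1$. When an atom of velocity $v$ reaches $X+rn$ with $q\cdot n>0$, the velocities become
\[
V^\star=V-2\kappa(q\cdot n)n,\qquad v^\star=v+2(1-\kappa)(q\cdot n)n,\qquad\kappa=\frac1{1+m}.
\]
A \emph{line} is a free trajectory $z(t)=x+tv$. It \emph{meets} the ball at time $t$ if $|z(t)-X_t|\le r$. The set of lines carries the measure
\[
\mu(\mathrm dz)=(\pi r^2)^{-1}\M_1(v)\d x\d v,
\]
which is invariant under translations of space and time. Initially $X_0=0$, the velocity $V_0$ has the centred Maxwellian law $\M$ of covariance $m^{-1}\mathrm{Id}$, and the atoms form an independent Poisson process of intensity $\mu$ outside the ball. We call this law $\G$.

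We use the following standard facts, see \cite{DGL} and \cite[Part I, Chapter 8]{Sp}. The motion is almost surely defined for all $t\in\R$, with locally finitely many collisions, none of them grazing or multiple. The state seen from the ball is stationary, and its law is invariant under time reversal. Finally there is the \emph{flux formula}: collisions for which the state is $\omega$ plus an atom $(X+rn,v)$ occur with intensity $\G(\mathrm d\omega)\Lambda(\mathrm dn,\mathrm dv)\d t$, where
\begin{equation}\label{flux}
\Lambda(\mathrm dn,\mathrm dv)=\pi^{-1}(q\cdot n)_+\M_1(v)\d n\d v .
\end{equation}
In particular,
\begin{equation}\label{speed}
\P\Big(\sup_{[0,t]}|V|>U\Big)\le C(1+t)e^{-mU^2/4},
\end{equation}
and an atom faster than $U$ enters or leaves a collision during $[0,t]$ with probability at most $C(1+t)e^{-U^2/4}$.

Constants $C,c$ may depend on $m$ and on the test functions. They do not depend on $r$ unless we write $C_r$. We write $B_\rho$ for the ball of radius $\rho$ about the origin, and $\|\cdot\|$ for the total variation norm.

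\subsection{Histories}
The \emph{history} $h$ on an interval $[t_0,t]$ consists of the velocity of the ball and the data $(n,v)$ of its collisions during this interval. The atoms which took part in these collisions are \emph{known}; their present lines are determined by $h$. The \emph{shadow} $\Sigma(h)$ is the set of lines which meet the ball during $[t_0,t)$. Adding or removing atoms on lines outside the shadow does not change $h$. So the strong Markov property of Poisson processes gives:

\medskip
\noindent(H) \emph{Given $h$, the gas at time $t$ consists of the known atoms and of a Poisson process of intensity $\mu$ on the complement of $\Sigma(h)$.}
\medskip

We denote by $\P_h$ the resulting law of the future. Collisions with atoms which are not known are called \emph{fresh}. Their intensity is $\Lambda$, restricted to lines outside the shadow. We write $h\oplus(n,v)$ for $h$ followed at once by the fresh collision $(n,v)$, and $\Lambda^{\rm sh}(h)$ for the $\Lambda$-measure of the $(n,v)$ whose line is in the shadow. A \emph{stationary history} is one sampled from the equilibrium dynamics. All this applies equally in reversed time.

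The known atoms are exactly the fresh atoms of the reversed motion started at time $t$. Let $0\le g\le g_0$ be a deterministic function of the line, with positions measured from $X_t$. Let $a\ge0$, and let $\Sigma_a$ be the shadow of $[t_0,t-a]$. Then the sum of $g$ over the known atoms last hit before $t-a$ has mean at most $\E\int_{\Sigma_a}g\d\mu$. The exponential martingale shows that, with probability at least $1-e^{-y}$,
\begin{equation}\label{LD}
\sum_{z\text{ last hit before }t-a}g(z)\le2\int_{\Sigma_a}g\d\mu+g_0y .
\end{equation}

\subsection{Two geometric estimates}
For a Lipschitz path $X$ on an interval $I$, put $\nu_X^\rho=\delta_{s_0}+\rho^{-1}(1+|\dot X_s|)\d s$, where $s_0$ is any point of $I$. A line which comes within $\rho$ of $X$ is either within $2\rho$ at time $s_0$, or crosses the region between these two distances. Hence
\begin{equation}\label{thick}
\mathbf 1\Big\{\inf_I|z-X|\le\rho\Big\}\le(1+|v|)\int_I\mathbf 1\{|z(s)-X_s|\le2\rho\}\,\nu^\rho_X(\mathrm ds).
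\end{equation}

\begin{lemme}\label{lines}
Let $X,Y$ be paths on $I,I'$. The lines which come within $r$ of $X$ and within $\rho$ of $Y$ have $\mu$-measure at most
\[
Cr\int_I\int_{I'}\min\Big(1,\frac{\rho^3}{|t-s|^3}\Big)\nu_Y^\rho(\mathrm dt)\,\nu_X^r(\mathrm ds).
\]
For lines faster than $U$ this bound can be multiplied by $e^{-U^2/4}$. The $(n,v)$ at time $t$ whose line meets the ball during $I$ have $\Lambda$-measure at most
\[
C(1+|V_t|)\int_I\min\Big(1,\frac{r^3}{|t-s|^3}\Big)\nu_X^r(\mathrm ds).
\]
\end{lemme}

\begin{proof}
Use \eqref{thick}. For given $s,t$, the position $z(s)$ lies in a ball of radius $2r$, and then $v$ lies in a ball of radius $2\rho/|t-s|$. The last bound is obtained in the same way.
\end{proof}

With probability $1-O(\sqrt r)$ there is no collision during the last $\sqrt r$ time units, and then no line now entering the ball met it during that time. By Lemma \ref{lines} and the Cauchy--Schwarz inequality, a stationary history of any length therefore satisfies
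\begin{equation}\label{BG}
\E\Lambda^{\rm sh}(h)\le Cr^{1/4}.
\end{equation}
By the flux formula this also bounds the intensity of recollisions. We recover the Boltzmann--Grad limit: on a bounded time interval, with probability tending to $1$ as $r\to0$, the velocity coincides with the jump process generated by $\mathcal L$.

The next lemma says that the ball is unlikely to meet a given line.

\begin{lemme}\label{trans}
Let $z$ be a fixed line with velocity $v$, and let $R,b,D\ge1$. Then
\begin{enumerate}[(i)]
\item $\P(z\text{ meets the ball after time }rR)\le C(1+|v|)R^{-1/4}$;
\item $\P(z\text{ meets the ball during }[b,b+1])\le C(1+|v|)b^{-4/3}$;
\item $\P(|z(rR)-X_{rR}|\le rD)\le CD^3/R$;
\item if $|z(0)|\ge rD$ and $D\ge16(1+|v|)^2$, then $z$ meets the ball at a positive time with probability at most $C(1+|v|)D^{-1/8}$.
\end{enumerate}
\end{lemme}

\begin{proof}
Let $r\le\theta\le t$, and let $E$ be the event that $z$ meets the ball during $[t,t+\theta]$. Put $U=\log(2+t/r)$ and $w_0=(1+tU)^{-1/2}$. Let $\P^w$ be the law obtained by adding $w$ to all initial velocities. By Galilean invariance it is the law of $X_s+sw$. Integrating \eqref{thick} in $w$, we find $w$ with $|w|\le w_0$ and
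\[
\P^w(E)\le p:=C(1+|v|)\,r^2\theta\,(w_0t)^{-3}.
\]
Stop the history at time $2t$ or when $|V|$ exceeds $U$. Its likelihood ratio $\mathrm d\P/\mathrm d\P^w$ is that of $V_0$ times that of the point process of fresh collisions. The tenth moment of this ratio is at most $C\exp(C|w|^2tU)\le C$. H\"older's inequality and \eqref{speed} give
\[
\P(E)\le Cp^{9/10}+C(r/t)^2 .
\]
Taking $\theta=1$ and $t=b$ gives (ii). For $\theta=t$ we have $p\le C(1+|v|)(r/t)^{1/2}U^{3/2}$, and summing over $t=2^krR$ gives (i). The same argument at the single time $t=rR$, with $p=C(rD/(w_0t))^3$, gives (iii). In case (iv) a meeting before time $r\sqrt D$ requires a speed above $\sqrt D/4$, so (iv) follows from (i) and \eqref{speed}.
\end{proof}

\section{Entropy estimate for the mechanical dynamics}\label{sec:ent}

From now on $S$ is a time scale, larger than a constant which depends on $m$ but not on $r$. We set
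\[
A=10^5,\qquad T=S^{1/5000},\qquad L=T^{50}=S^{1/100},\qquad W=\Big(\frac{12A\log S}m\Big)^{1/2}.
\]
An event is \emph{negligible} if its probability at equilibrium is $O(S^{-2A})$. By \eqref{speed}, it is negligible that $|V|$ exceeds $W$ during $[-S^{32},3S]$.

\subsection{Safe histories}
Let $h$ end at time $t$, and start an independent equilibrium trajectory from $X_t$ at time $t$. Let $p(z)$ be the probability that the line $z$ meets it, and $p_b(z)$ the probability that this happens during $[t+b,t+b+1]$. Define
\[
H(h)=\sum_{z\text{ known}}p(z)+\int_{\Sigma(h)}p\d\mu,
\]
and define $H_b(h)$ likewise with $p_b$. By the Mecke formula, $H(h)$ bounds the probability that the independent trajectory meets the line of a known atom, or has a fresh collision whose line is in $\Sigma(h)$. The quantity $H_b(h)$ does the same for $[t+b,t+b+1]$.

Given $\eta>0$, we call $h$ \emph{safe} if
\[
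|V_t|\le1,\quad H(h)\le\eta,\quad\Lambda^{\rm sh}(h)\le\eta,\quad H_b(h)\le b^{-5/4}\ \text{ for all integers }b\ge L .
\]
A safe history remains safe when its beginning is cut off. The constant $\eta$ will be chosen in Section \ref{sec:rel}, depending only on $m$. This section proves the following.

\begin{propo}\label{safe}
There is an absolute constant $m_0$ such that, for $m\ge m_0$ and $r\le r_0(m,\eta)$, the following event has probability at least $1-S^{-A}$. The speed is at most $\log S$ on $[-S^{32},3S]$, and in every subinterval of $[0,3S]$ of length $L$, the times $t$ for which the history on $[-S^{32},t]$ is not safe have measure at most $L/10$.
\end{propo}

\subsection{Fast collisions as a noise}
Call a collision \emph{fast} if
\[
|V\cdot n|\le W,\qquad|V^\star\cdot n|\le W,\qquad3W\le q\cdot n\le5W .
\]
Then $v\cdot n\le-2W$ and $v^\star\cdot n\ge2W$. As long as the speed of the ball stays below $W$, the incoming line has never met the ball and the outgoing line does not meet it again.

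We define a \emph{modified process} by two rules. An atom about to make a fast collision is moved instead to the antipodal point $X-rn$, and no velocity changes. Independently, $V$ jumps to $V^\star$ at the rate $\Lambda$ restricted to fast $(n,v)$. The jumps are recorded in the history as collisions, and the antipodal moves are not recorded. By (H), the true and modified histories have the same law until the speed exceeds $W$. It is therefore enough to prove Proposition \ref{safe} for the modified process, which we use in the rest of this section.

The antipodal move maps the states preceding a fast collision bijectively onto the states following one, and preserves flux and energy. So the deterministic part of the modified process preserves $\G$. The jumps act on $V$ alone, have bounded rate, and are reversible for $\M$. Their Dirichlet form is
\[
\mathcal D(F)=\frac12\int\M(V)\int_{\rm fast}\big[F(V^\star)-F(V)\big]^2\Lambda(\mathrm dn,\mathrm dv)\d V .
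\]
Let $\bar F$ be the $\M$-average of $F$ over $|V|\le W$. Lemma A.1 gives
\begin{equation}\label{gap}
\gamma\int_{|V|\le W}(F-\bar F)^2\M\d V\le\mathcal D(F),\qquad\gamma=e^{-20W^2}=S^{-240A/m}.
\end{equation}
We take $m_0$ so large that $\gamma\ge T^{-1/100}$, and draw two consequences.

A \emph{reset} replaces $V$ by an independent sample of $\M$. Let $\mathsf R$ be its action on densities with respect to $\G$. Let $f_t$ be the density of the state at time $t$, and assume $f_0\le S^{3A/2}$. Then $f_t\le S^{3A/2}$ for all $t$. The entropy $\int f_t\log f_t\d\G$ is initially at most $C\log S$. It is unchanged by the flow, and the jumps dissipate it at a rate at least $4\int\mathcal D(\sqrt{f_t})\d\G$. Moreover $\|f-\mathsf Rf\|_1\le4\|\sqrt f-\mathsf R\sqrt f\|_2$, and the region $|V|>W$ has $f_t$-mass $O(S^{-A})$. With $L_1=T^{40}$, we deduce from \eqref{gap} that
\begin{equation}\label{reset}
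\frac1{L_1}\int_0^{2L_1}\|f_t-\mathsf Rf_t\|_1\d t\le T^{-19}.
\end{equation}

Next, let $e$ be a unit vector. By \eqref{gap},
\[
\lambda\int_{|V|\le W}(V\cdot e)F^2\M\d V-\mathcal D(F)\le\frac{\lambda^2W^2}\gamma\int F^2\M\d V .
\]
The Feynman--Kac formula then bounds $\E\exp(\lambda\int_0^aV\cdot e\,\mathbf 1_{|V|\le W}\d t)$ by $\exp(a\lambda^2W^2/\gamma)$. By Chebyshev's inequality and a union bound over integer endpoints, outside a negligible event,
\begin{equation}\label{LLN}
|X_t-X_s|\le T^{-1/8}(t-s)\quad\text{for }s,t\in[-S^{32},3S],\ t-s\ge T^{1/2}.
\end{equation}

\subsection{Escape from cages}
Put $u_*=2T^{-1/8}$ if $r\ge T^{-1/2}$, and $u_*=\infty$ otherwise. A time $t$ is \emph{clear} if
\begin{itemize}
\item the history on $[t-rT,t]$ satisfies $|V_t|\le1$, $H\le\eta/2$ and $\Lambda^{\rm sh}\le\eta/2$;
\item no atom of speed at most $u_*$ is within $r\log^{40}S$ of $X_t$ at time $t$.
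\end{itemize}
At equilibrium $\E H\le Cr$ by Lemma \ref{lines}, and the mean number of atoms violating the second condition tends to $0$ as $S\to\infty$. With \eqref{BG}, a given time is clear with probability at least $0.999$ for large $m$ and small $r$. The main step is to obtain a similar bound far from equilibrium.

\begin{lemme}\label{clear}
If $f_0\le S^{3A/2}$, the expected measure of the clear times in $[rT,L_1]$ is at least $0.95L_1$.
\end{lemme}

\begin{proof}
In Steps 1--3 lengths and times are measured in units of $r$, so the ball has radius $1$ and the gas has density $r/\pi$. In these steps the initial law is $\G$, which is preserved by resets.

\smallskip\emph{Step 1: freezing the ball.} Start from $X_0=0$ and make a reset at every multiple of $T^{-10}$ up to time $\tau=T^7$. Put $\delta=1/T$ and call $B_{1+\delta}$ the \emph{shell}. Outside a negligible event, $|V|\le W$, the atoms which touch the ball have speeds at most $\log S$, at most $\tau\log S$ initial lines meet $B_2\times[0,\tau]$, and there are at most $\tau\log S$ jumps.

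As long as $|X|\le\delta$, the radial velocity $v\cdot x/|x|$ of each atom is nondecreasing, and a collision increases it by at least half the impulse. Each atom thus receives a total impulse at most $4\log S$. Apart from the resets, the total variation of $V$ is at most $C\tau\log^2S$. So $X$ differs by at most $CT^{-3}\log^2S$ from the Gaussian walk formed with the reset velocities. This walk stays below $T^{-3/2}\log S$ outside a negligible event. Hence $|X|\le\delta$ on $[0,\tau]$, outside a negligible event.

On this event $|x|^2$ is convex along the path of each atom, with second derivative at least $2|v|^2$. (A path with an antipodal move is counted as two paths.) While the atom is in the shell, $|x|^2$ varies by at most $4\delta$. So it spends a time at most $C\sqrt\delta\log S$ in the shell with speed above $1/\log S$. Summing over atoms,
\begin{equation}\label{shell}
\big|\{t\le\tau:\text{some atom in the shell has speed}>1/\log S\}\big|=o(\tau).
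\end{equation}

\smallskip\emph{Step 2: trials.} Let $\theta$ be uniform in $[0,1]$ and let $t_j=(j+\theta)T^6$ for $0\le j<J=\lfloor T\rfloor-1$. Let $\theta'$ be uniform in $[0,D]$, where $D$ is a constant chosen below. The $j$-th \emph{trial} follows the frozen process until $t_j$, makes resets at $t_j$ and $t_j+\theta'$, and makes no other reset. It \emph{succeeds} if the time $t_j+\theta'+T$ is clear and $X$ has stayed in $B_{T^2/2}$.

Let $s_j$ be the conditional probability of success given the position and the state at $t_j$. It involves only the atoms whose lines meet $Z_j=B_{T^2}\times[t_j,t_j+2T]$. We divide these atoms into three classes.
\begin{itemize}
\item \emph{Exceptional} atoms are in the shell at $t_j$ or have speed less than $T^{-3}$.
\item \emph{Incoming} atoms are the others whose lines avoid the shell during $[0,t_j]$. They have never been touched. Given $\theta$, they are the initial atoms of a deterministic set $\Omega_j$ of lines.
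\item \emph{Outgoing} atoms are the remaining ones. They have left the shell, and in the frozen process they move freely until $\tau$.
\end{itemize}
A line of speed at least $T^{-3}$ crosses $B_{2T^2}$ in a time at most $4T^5$, so it is relevant to at most one trial. In particular the sets $\Omega_j$ are disjoint.

By stationarity, the number of exceptional atoms is bounded by a Poisson variable of mean $O(1/T)$. It is negligible that it exceeds $k_0=10^4A$ for some $j$. Call $j$ \emph{admissible} if $|X|\le\delta$ up to $t_j$ and there are at most $k_0$ exceptional atoms, all of speed at most $1/\log S$. By \eqref{shell}, the proportion of inadmissible $j$ is $o(1)$ on average over $\theta$, outside negligible events.

\smallskip\emph{Step 3: most trials succeed.} Let $\mathcal G_j$ be generated by $\theta$ and by all the randomness of the frozen process except the initial atoms in $\bigcup_{i\ge j}\Omega_i$. It determines whether $j$ is admissible and, in that case, the exceptional and outgoing atoms. The incoming atoms are Poisson and independent of $\mathcal G_j$.

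Let $g_j(z)$ be the probability that the line $z$ does one of the following:
\begin{itemize}
\item it meets $B_{4D}\times[t_j,t_j+D]$;
\item it comes within $4D$ of an independent equilibrium trajectory started from the origin at time $t_j+\theta'$;
\item it is within $2\log^{40}S$ of that trajectory at time $t_j+\theta'+T$.
\end{itemize}
Put $Y_j=B_{4D}\times(-\infty,t_j+D]$. Lemma \ref{lines} gives
\begin{equation}\label{gj}
\int_{\{z\text{ meets }Y_j\}}g_j\d\mu\le C_Dr+o(1).
\end{equation}
We claim that, for admissible $j$,
\begin{equation}\label{success}
\E[s_j\mid\mathcal G_j]\ge0.99-\sum_{z\text{ outgoing}}g_j(z).
\end{equation}

With probability at least $0.998$ the velocity chosen at $t_j$ has modulus in $[c,1]$. Consider the motion of the ball among the exceptional atoms alone. Since $m\ge1200k_0$ for large $m_0$, Lemma A.2 applies. Given $D_0$, we can thus choose $D$ so that, with probability $0.999$, all exceptional atoms are at distance at least $D_0$ from the centre at time $t_j+\theta'$. They then have speeds at most $3$, and the centre has stayed in $B_{2D}$. This is the actual motion unless a jump occurs, which has probability $O(Dr)$, or another atom meets $B_{4D}\times[t_j,t_j+D]$.

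From time $t_j+\theta'$ on, compare the trial with an equilibrium process. It starts at the end point of the above motion, with the velocity given by the second reset. Its gas consists of the incoming atoms whose lines avoid $Y_j$, completed by an independent Poisson process on all other lines. Its final time is clear with probability at least $0.999$, and it stays in $B_{T^2/2}$ with probability $1-o(1)$. The trial can have a worse outcome only because of atoms which the two processes do not share.
\begin{itemize}
\item Exceptional atoms matter with probability at most $Ck_0D_0^{-1/8}+o(1)$, by Lemma \ref{trans}(iii) and (iv).
\item Outgoing atoms matter with probability at most $\sum g_j(z)$.
\item The other relevant atoms are Poisson, on lines which meet $Y_j$, or meet $Z_j$ with speed less than $T^{-3}$. They matter with probability at most $C_Dr+o(1)$, by \eqref{gj}.
\end{itemize}
Choosing $D_0$, then $D$, then $r_0$, we obtain \eqref{success}.

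The outgoing atoms of all trials are present at time $\tau$, when the gas seen from the ball is Poisson. As $|X_\tau|\le\delta$, we may pass to this frame by increasing all the radii above by $1$. Each line contributes to one trial at most. So \eqref{gj} and the exponential bound for Poisson sums give
\[
\sum_j\sum_{z\text{ outgoing}}g_j(z)\le(C_Dr+o(1))J
\]
outside a negligible event. The variable $s_j\mathbf 1\{j\text{ admissible}\}$ is $\mathcal G_{j+1}$-measurable. By Azuma's inequality, outside a negligible event, $J^{-1}\sum_js_j$ is at least $0.98$ minus the proportion of inadmissible $j$.

\smallskip\emph{Step 4: removing the resets.} Negligible events have probability $o(1)$ under every $f_t$. So a trial with uniformly chosen $j$, begun at any time $t$ from the state of the process, succeeds with probability at least $0.97$. It uses at most $T^{17}+3$ resets, at times independent of the dynamics. Markov operators contract $L^1$, so resets at times $t+u_i$ change the law of the state after the last of them by at most $\sum_i\|f_{t+u_i}-\mathsf Rf_{t+u_i}\|_1$. Averaged over $t\in[0,L_1]$, this is $O(T^{-2})$ by \eqref{reset}. Whether the final time is clear depends only on the evolution after the last reset. Since a trial lasts at most $2T^7=o(L_1)$, the lemma follows.
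\end{proof}

\begin{proof}[Proof of Proposition \ref{safe}]
Consider the states from which the expected measure of clear times in $[rT,L_1]$ is below $0.95L_1$. They have $\G$-measure less than $S^{-3A/2}$, since otherwise conditioning on them would contradict Lemma \ref{clear}. Cut $[0,3S]$ into blocks of length $L_1$ and apply Azuma's inequality to each run of $\lfloor T^{10}\rfloor$ blocks. With probability $1-O(S^{1-3A/2})$, the times which are not clear have measure at most $0.07L$ in every interval of length $L$.

It remains to show that, for each fixed $t$, it is negligible that $t$ is clear and its history unsafe. Fubini's theorem and Markov's inequality then finish the proof. We may assume \eqref{LLN}, that $|V|\le W$, and that known atoms have speeds at most $\log S$.

Call \emph{old} the shadow of $[-S^{32},t-rT]$ and the known atoms last hit before $t-rT$. By Lemma \ref{lines}, the old shadow contributes $O(W/T)$ to $H$ and to $\Lambda^{\rm sh}$. Atoms recorded at old jumps are at distance at least $rTW$ from $X_t$. Any other old atom within $r\log^{40}S$ of $X_t$ would have speed at most $u_*$, by \eqref{LLN} when $u_*$ is finite. This is excluded at a clear time. So every old atom has $p(z)\le\log^{-3}S$, by Lemma \ref{trans}(iv). Apply \eqref{LD} to $p\mathbf 1\{p\le\log^{-3}S\}$ with $y=\log^2S$. The old atoms contribute $o(1)$ to $H$.

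Finally $\int_{\Sigma}p_b\d\mu\le CWb^{-2}$ by Lemma \ref{lines}, and $p_b\le Cb^{-4/3}\log S$ on the known atoms by Lemma \ref{trans}(ii). Using \eqref{LD} with $y=\log^2(Sb)$, we get $H_b\le Cb^{-4/3}\log^3(Sb)\le b^{-5/4}$ for all integers $b\ge L$, outside a negligible event.
\end{proof}

\section{Relaxation rate given the past}\label{sec:rel}

\subsection{A coupling estimate}
We return to the true dynamics and introduce a variant with finite memory. Fix $K\ge\sqrt S$ and a sequence of times spaced by $K$. The \emph{$K$-forgetful process} evolves according to (H), but at each of these times its history is cut down to the last $K$ time units. The value $K=\infty$ gives the true process. If the forgetful process starts from a stationary history, then between two cuts its remembered history has the law of a stationary history. In particular $V_t$ has law $\M$, and Proposition \ref{safe} applies between cuts.

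Call the future \emph{regular} if, during the next $2S$ time units, $|V|\le\log S$ and the unsafe times have measure at most $L/5$ in every interval of length $L$. Put
\[
\varepsilon(h)=S^{1-A}+\P_h(\text{the future is not regular}).
\]
For stationary histories of length at most $S^{31}$, Proposition \ref{safe} gives
\begin{equation}\label{palm}
\E\,\varepsilon(h)\le CS^{1-A},\qquad\E\sum_{\text{collisions}}\varepsilon(h_+)\le CS^{(1-A)/2}.
\end{equation}
The sum runs over the collisions, in a unit time interval, with atoms not hit during the preceding time unit. Here $h_+$ is the history just after the collision, cut at a fixed length, at a fixed time, or at the previous collision of the same atom. In each case $\P_{h_+}$ is the conditional law of the future, by (H) and the flux formula. The number of terms has a bounded second moment, so the second bound follows from the Cauchy--Schwarz inequality.

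\begin{propo}\label{coupling}
Let $m\ge m_0$ and $r\le r_0(m)$, and let $h$ end at time $0$. Under $\P_h$:
\begin{enumerate}[(i)]
\item $\|\mathrm{law}(V_u)-\M\|\le CS^{-1.22}+C\varepsilon(h)$ for $u\in[S,S+1]$;
\item a given line of speed at most $\log S$ meets the ball during $[S,S+1]$ with probability at most $CS^{-1.22}+C\varepsilon(h)$;
\item if $K=\infty$, the law of the history on $[S,\infty)$ is within $CS^{-1/8}+C\varepsilon(h)$ of the stationary one;
\item if $K\le S^{0.95}$, then $\|\mathrm{law}(V_S)-\M\|\le C\varepsilon(h)$.
\end{enumerate}
\end{propo}

\begin{proof}
We couple the process with a second copy which has the same cuts, an empty history and initial law $\M$.

A collision can be parametrized by $V^\star$ and by the component $v_\perp$ of $v$ orthogonal to $n$. In these variables $\Lambda$ has density $\M_1(v)/(8\pi\kappa^3\,q\cdot n)$. For $|V|\le1$ it therefore dominates $c_1$ times the probability law under which $V^\star$ follows $\M$ conditioned on $|V^\star|\le1$, and $v_\perp$ is uniform in the unit disc. Here $c_1=c_1(m)\in(0,1)$. We fix $\eta=c_1/100$.

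The coupling alternates two phases. In a \emph{waiting phase}, a common clock runs at rate $c_1$ whenever both histories are safe. The remaining collision intensities are realized independently. When the clock rings, it proposes to both copies collisions of the above law with the same $V^\star$. A copy rejects the proposal if the line is in its shadow.

A \emph{common phase} then begins. Both copies follow, up to translation, one process started from $V^\star$ with an empty history. The phase \emph{fails} at once if a proposal was rejected. Otherwise it fails when this process meets the line of an atom known to one of the copies at the start of the phase, or has a fresh collision in one of their earlier shadows, unless these have been forgotten. By (H), both copies have the correct law until then. At a failure each follows its own dynamics, and a new waiting phase begins.

A rejection has probability at most $0.02$. The law of $V^\star$ is at most $2\M$. So the two safe histories cause a failure with probability at most $4\eta$, and a failure at a delay in $[b,b+1]$, $b\ge L$, with probability at most $Cb^{-5/4}$.

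There remain the two atoms emitted at the ring. Their components $v_\perp$ are independent of the later common trajectory. Each is thus within $2r$ of the centre at delay $u$ with conditional probability at most $Cr^2/u^2$. By \eqref{thick}, they are met after delay $\sqrt r$ with probability $O(\sqrt r)$, and during $[b,b+1]$ with probability $O(b^{-2})$. An earlier meeting needs a collision before delay $\sqrt r$, which has probability $O(\sqrt r)$. Hence, for small $r$,
\begin{equation}\label{fail}
\P(\text{failure})\le\tfrac12,\qquad\P(\text{failure at a delay in }[b,b+1])\le Cb^{-5/4}\quad(b\ge L),
\end{equation}
conditionally on the past.

Call \emph{accident} a waiting phase which begins before $S+2$ and lasts longer than $L$, and stop the construction there. If both futures are regular, both histories are safe for at least half of any interval of length $L$. The mean number of waiting phases is at most $2$. So an accident has probability at most $C\varepsilon(h)+2e^{-c_1L/2}\le C\varepsilon(h)$.

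Let $0=y_0<y_1<\dots$ be the starting times of the waiting phases, with $y_k=\infty$ if there is no such phase. Put $\Phi(x)=(1+|x|/L^2)^{-5/4}$. A shift by at most $2L+1$ changes $\Phi$ by a factor $1+o(1)$. Splitting the sum at $b=|x|/2$, one finds $\sum_{b\ge L}b^{-5/4}\Phi(x-b)\le CL^{-1/4}\Phi(x)$. So \eqref{fail} gives
\[
\E\Phi(S-y_{k+1})\le\tfrac34\E\Phi(S-y_k),\qquad\sum_k\E\Phi(S-y_k)\le4L^{5/2}S^{-5/4}\le4S^{-1.22}.
\]
Without an accident, the velocities can differ at time $u$ only if some $y_k$ lies in $[u-L,u]$. This proves (i).

For (ii), either some $y_k$ lies in $[S-2L,S+1]$, or the line is met during a common phase with $y_k<S-2L$. By Lemma \ref{trans}(ii), the latter has conditional probability at most $C(S-y_k)^{-4/3}\log S\le C\Phi(S-y_k)$. That lemma holds for the forgetful process with the same proof.

For (iii), the probability that some common phase fails after a delay $\sqrt S$, or that there are more than $\sqrt S/4$ failures, is $O(S^{-1/8})$. For (iv), a common phase cannot fail after a delay $2K$, so a disagreement at time $S$ needs an accident or at least $S/(4K)$ failures.
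\end{proof}

We measure the distance to equilibrium at scale $S$ by
\[
d_S(h)=S^{6/5}\sup_{u\in[S,S+1]}\|\mathrm{law}_h(V_u)-\M\|+S^{10}\,\P_h\Big(\sup_{[0,S+1]}|V|>S^{1/100}\Big).
\]
By Proposition \ref{coupling},
\begin{equation}\label{deps}
d_S(h)\le\tfrac12+CS^{10}\varepsilon(h).
\end{equation}

\begin{nb}\label{L2}
Let $\nu$ be a measure on histories, of bounded mass, with $\nu(d_S>3)\le CS^{-10}$ for all large $S$. Then the event $\sup_{[0,u]}|V|>U$ has measure at most $CU^{-1000}$ for $U\ge C(1+u)^{1/100}$. Split a function $\psi$ of quadratic growth at this level. Since $\frac65-\frac1{50}>\frac98$, we get
\[
\Big\|\E_h\psi(V_u)-\int\psi\M\Big\|_{L^2(\nu)}\le C(1+u)^{-9/8}.
\]
For $S>u$ only the part of $d_S$ concerning the speed is used.
\end{nb}

\subsection{Long histories and prescribed collisions}
We first remove the restriction on the length of the history.

\begin{lemme}\label{trunc}
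Let $h$ be a stationary history of any length, let $h'$ be its last $R\ge1$ time units, and let $\rho\ge2$. There is $\zeta(h)\in[0,1]$, with $\E\zeta\le C\rho^3R^{-2}$, such that $\P_h$ and $\P_{h'}$ can be coupled to agree, with probability at least $1-\zeta(h)$, until time $\rho$ or until the ball has moved by $\rho/2$. The same holds for $h\oplus(n,v)$ and $h'\oplus(n,v)$, for every fresh $(n,v)$.
\end{lemme}

\begin{proof}
Consider the lines which meet $B_\rho\times[0,\rho]$. Add the number of such lines which carry an atom last hit before $-R$ to the $\mu$-measure of such lines which met the ball before $-R$. Let $\zeta$ be the minimum of this sum and $1$. Now use (H) and Lemma \ref{lines}.
\end{proof}

We shall use this with $R=\ell_1:=S^{30}$ and $\rho=S^2$, so that $\E\zeta\le CS^{-54}$. Together with \eqref{palm} and Proposition \ref{coupling}, it shows that for a stationary history of any length, outside an event of probability $CS^{-20}$,
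\begin{equation}\label{quenched}
d_S(h)\le3,\qquad\sup_{z:\,|v|\le\log S}\P_h(z\text{ meets the ball during }[S,S+1])\le S^{-6/5}.
\end{equation}

Estimate \eqref{palm} controls collisions only on average over $v$, whereas the tail comes from $v$ close to $0$. Galilean invariance gives a bound for every $v$. Define a measure on pairs $(h,n)$, where $h$ is a stationary history ending at $0$, by
\[
\mathbf Q_v(\mathrm dh,\mathrm dn)=((V_0-v)\cdot n)_+\mathbf 1\{(n,v)\text{ is fresh}\}\,\P(\mathrm dh)\d n .
\]

\begin{lemme}\label{pinned}
For $K=\infty$, histories of length $\ell_1$ and every $v\in\R^3$,
\[
\M_1(v)\,\mathbf Q_v\big(d_S(h\oplus(n,v))>2\big)\le CS^{-1300}.
\]
\end{lemme}

\begin{proof}
This is trivial for $|v|>\log S$. Otherwise, by \eqref{palm}, there is $v'$ with $|v-v'|\le S^{-2000}$ and $\M_1(v)\mathbf Q_{v'}[\varepsilon(h\oplus(n,v'))]\le S^{-2000}$. Add $w=v-v'$ to all velocities in the experiment with $v'$. We obtain the experiment with $v$, except that the initial law at time $-\ell_1$ is $\P^w$.

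Stop both experiments at time $S+1$ or when the speed exceeds $S$. As in Lemma \ref{trans}, their likelihood ratio is within $C|w|S^{20}$ of $1$ in $L^2$. If two joint laws are close in total variation, then their conditional laws given $(h,n)$ differ on average by at most twice as much. The shift by $w$ changes $\M$ by $O(|w|)$, and keeps a speed at most $\log S$ below $S^{1/100}$. We conclude by Proposition \ref{coupling}(i) and Markov's inequality.
\end{proof}

The laws $\P^w$ and $\P$ are equivalent on the lines meeting any bounded region of space-time. So the same change of frame shows that, for every $v$ and not only almost every $v$, the motion after the collision is $\mathbf Q_v$-almost surely well defined, without grazing or multiple collisions.

\section{The long-time tail}\label{sec:tail}

Let $\psi$ be continuous with $|\psi|\le C(1+|V|^2)$. Taking the whole past as history, we define its \emph{response to an atom at rest} by
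\begin{equation}\label{ar}
a_r(\psi)=\int_0^\infty\alpha_r(\psi,u)\d u,\qquad\alpha_r(\psi,u)=\frac1\pi\mathbf Q_0\big[\E_{h\oplus(n,0)}\psi(V_u)-\E_h\psi(V_u)\big].
\end{equation}
By Lemmas \ref{trunc} and \ref{pinned}, \eqref{quenched} and Remark \ref{L2},
\begin{equation}\label{alpha}
|\alpha_r(\psi,u)|\le C(1+u)^{-9/8},\quad\text{uniformly in }r\le r_0 .
\end{equation}
So $a_r$ is well defined. It is linear and invariant under orthogonal transformations of $V$. In particular it vanishes on constants and on odd functions.

\begin{theo}\label{main}
There is an absolute constant $m_0$, and for each $m\ge m_0$ there is $r_0>0$, such that the following holds for every $0<r\le r_0$. For all continuous $\varphi,\psi$ of at most quadratic growth,
\[
\lim_{t\to\infty}t^3\Cov\big(\varphi(V_0),\psi(V_t)\big)=\frac{r^2}{\sqrt{8\pi}}\,a_r(\varphi)\,a_r(\psi).
\]
\end{theo}

The proof occupies the next two subsections. We assume that $\varphi$ and $\psi$ have mean zero under $\M$.

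\subsection{An exact ring formula}
Let $K=t^{0.95}$. Consider the $K$-forgetful process started at time $0$ from $\M$ with an empty history, with cuts at the multiples of $K$. At time $s$ it remembers $[\sigma(s),s]$, where $\sigma(s)=K(\lfloor s/K\rfloor-1)_+$. Let $\mathcal C(t)$ and $\mathcal C^K(t)$ be the means of $\varphi(V_0)\psi(V_t)$ for the true and the forgetful process.

For $s'<s$ and $n',n\in\mathbb S^2$, consider the line which passes through $X_{s'}+rn'$ at time $s'$ and through $X_s+rn$ at time $s$. Its velocity is
\begin{equation}\label{v}
v=\frac{X_s+rn-X_{s'}-rn'}{s-s'}.
\end{equation}
Call it \emph{free} if it does not meet the ball during $(s',s)$. We define the \emph{bridge measure} on the stationary history on $[s',s]$ and on $(n',n)$ by
\[
\B_{s',s}[F]=\E\iint F\,\M_1(v)\,((v-V_{s'})\cdot n')_+\,((V_s-v)\cdot n)_+\mathbf 1_{\rm free}\d n'\d n .
\]
The density of its first marginal with respect to $\P$ is at most $C(1+|V_{s'}|)(1+|V_s|)$. Hence, for functions $F$ of the history alone,
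\begin{equation}\label{CS}
\B_{s',s}[|F|]\le C(\E F^2)^{1/2}.
\end{equation}

Let $\Delta^+$ be the change in the conditional expectation of $\psi(V_t)$, for the forgetful process, when the collision $(n,v)$ is appended to the history on $[\sigma(s),s]$. Let $\Delta^-$ be the change in the conditional expectation of $\varphi(V_0)$, for the true process run backwards, when the collision with this line at time $s'$ is appended to the reversed history on $[s',s]$.

\begin{propo}\label{ring}
One has
\begin{equation}\label{ringeq}
\mathcal C(t)-\mathcal C^K(t)=\frac{r^2}\pi\int_0^t\d s\int_0^{\sigma(s)}\frac{\B_{s',s}[\Delta^-\Delta^+]}{(s-s')^3}\d s' .
\end{equation}
\end{propo}

\begin{proof}
Let $F_s$ be the forgetful conditional expectation of $\psi(V_t)$, evaluated at the true history on $[\sigma(s),s]$. Between two cuts the true and forgetful histories have the same law. So $F_s$ is there a square integrable martingale for the filtration of this history, which is generated by the initial velocity and the fresh collisions. At the cuts $F_s$ does not change. Therefore
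\[
\psi(V_t)-F_0=\int_0^t\!\!\int\Delta^+\,\big[N(\mathrm ds,\mathrm dn,\mathrm dv)-\Lambda_s(\mathrm dn,\mathrm dv)\d s\big].
\]
Here $N$ counts the collisions with atoms not hit during $[\sigma(s),s)$, and $\Lambda_s$ is the restriction of $\Lambda$ to the lines outside the shadow of this interval.

Multiply by $\varphi(V_0)$, take expectations, and apply the flux formula to $N$. This gives
\[
\mathcal C(t)-\mathcal C^K(t)=\int_0^t\E\int\Delta^+\,\big[\varphi(\widetilde V_0)-\varphi(V_0)\big]\Lambda_s(\mathrm dn,\mathrm dv)\d s,
\]
where $\widetilde V$ is obtained by adding the atom $(X_s+rn,v)$ at time $s$ and running the dynamics backwards.

The bracket vanishes unless the line of this atom meets the ball during $(0,\sigma(s))$. Let $s'$ be the last such time and $n'$ the normal there. The two backward motions agree until $s'$, which is a stopping time for them. Conditioning on the history on $[s',s]$ replaces the bracket by $\Delta^-$. Finally, for fixed $s$ and $n$, the change of variables \eqref{v} has
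\[
\mathrm dv=r^2(s-s')^{-3}\,|(v-V_{s'})\cdot n'|\d s'\d n' .\qedhere
\]
\end{proof}

\subsection{Estimates for the bridge measure}
Put $u=t-s$ and $u'=s'$. Below, $I$ and $I'$ are the ranges of $s$ and $s'$ corresponding to $u\in[k,k+1]$ and $u'\in[k',k'+1]$, for integers $k,k'\ge0$. Integrals are restricted to the domain of \eqref{ringeq}, on which $s-s'\ge K$.

\begin{lemme}\label{dom}
Uniformly for large $t$,
\[
\int_I\int_{I'}\B_{s',s}\big[|\Delta^-\Delta^+|\big]\d s'\d s\le C_r(1+k')^{-9/8}(1+k)^{-9/8}.
\]
\end{lemme}

\begin{proof}
Let $\nu$ be the integral of $\B_{s',s}$ over $I'\times I$. By the Cauchy--Schwarz inequality and Remark \ref{L2}, it suffices to prove $\nu(d_S>3)\le C_rS^{-10}$ for the four histories which define $\Delta^\pm$. For the two without an appended collision, this follows from \eqref{quenched} and \eqref{CS}. For the other two, Lemma \ref{trunc} and \eqref{CS} allow us to cut the history to length at most $\ell_1$, and then to estimate $\nu(d_S>2)$. Let $\ell$ be the distance between the left endpoints of $I'$ and $I$, and put $\ell_2=S^{200}$.

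Suppose that $\ell\le3\ell_2$. Undoing the change of variables \eqref{v}, we see that $\nu$ is at most $C_r\ell^3$ times the intensity of the collisions in \eqref{palm}. So \eqref{palm} and \eqref{deps} give the bound. For $S>t$, where only the speed is needed, use \eqref{speed} instead of \eqref{palm}.

Suppose that $\ell>3\ell_2$. Then $K>\ell_1+2S$ and the cuts play no role. The two ends are symmetric, and we treat the forward one. Fix $s$, let $h'$ be the history on $[s-\ell_1,s]$, and let $s_0$ be the left endpoint of $I'$. Put $Y=X_{s-2\ell_2}-X_{s_0}$. Apply Proposition \ref{coupling}(iii) in reversed time, at scale $\ell_2$. On an enlarged probability space, $Y$ is equal to a variable $Y'$ independent of $h'$, except with probability $CS^{-25}$.

By \eqref{CS} we may discard this event. We may also discard the cases where $|v|>\ell_2$, or $|V|>\ell_2$ somewhere on $I'\cup[s-2\ell_2,s]$. Then \eqref{v} places $v$ within $C\ell_2^2/\ell$ of $Y'/(s-s_0)$. Undo the change of variables, drop all other constraints, and use the independence of $Y'$ and $h'$. The remaining measure is at most
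\[
C_r\ell^3\Big(\frac{\ell_2^2}\ell\Big)^3\sup_v\M_1(v)\,\mathbf Q_v\big(d_S(h'\oplus(n,v))>2\big)\le C_rS^{-100}
\]
by Lemma \ref{pinned}.
\end{proof}

\begin{lemme}\label{limit}
For fixed $k,k'$, as $t\to\infty$,
\[
\int_I\int_{I'}\B_{s',s}[\Delta^-\Delta^+]\d s'\d s\to\pi^2\M_1(0)\int_{k'}^{k'+1}\!\!\alpha_r(\varphi,u')\d u'\int_k^{k+1}\!\!\alpha_r(\psi,u)\d u .
\]
\end{lemme}

\begin{proof}
The preceding proof and Remark \ref{L2} give bounds on the speeds which are uniform in $t$. We may therefore assume that $\varphi$ and $\psi$ are bounded. By these bounds and Lemma \ref{trunc} with $\rho=R^{1/10}$, we may also cut the histories in $\Delta^\pm$ to a fixed length $R$. The error tends to $0$ as $R\to\infty$, uniformly in $t$.

Next we require the line to be free only within time $R$ of $s'$ and of $s$. This adds lines which meet the ball during $I'$, during $I$, and during a unit interval $I_a$ at distance $a\ge R-2$ from the nearer of the two. For $R\ge1$ each line is counted at most once, so the added mass is at most $C_rt^3$ times the expected $\mu$-measure of these lines.

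By time reversal we may suppose that $I_a$ is nearer to $I$. The set of lines which meet the ball during $I'$ and $I_a$ is determined by the history up to the end of $I_a$. By Lemma \ref{lines}, its measure has $L^2$ norm at most $Ct^{-3}$, and at most $Ct^{-3}a^{-2}$ for lines faster than $\log a$. By \eqref{quenched}, outside an event of probability $Ca^{-20}$, each slower line meets the ball during $I$ with conditional probability at most $a^{-6/5}$. Summing over $a$, the added mass is at most $C_rR^{-1/5}$.

After these changes the integrand is $\M_1(v)\Psi^-(h^-,n',v)\Psi^+(h^+,n,v)$, where $h^\pm$ are the histories of length $R$ at the two ends. It is bounded by $C(1+|V_{s'}|)(1+|V_s|)$. For almost every history and normal, $\Psi^\pm$ is continuous at $v=0$. Indeed, the line with $v=0$ is almost never tangent to the past path of the ball, and the motion after the collision almost surely has finitely many collisions, none grazing or multiple.

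By \eqref{quenched} and Remark \ref{L2}, $\E|X_t|^2\le Ct$, so $v\to0$ in probability. By Proposition \ref{coupling}(iii), $h^-$ and $h^+$ become independent in total variation. The limit is therefore the product of the two integrals at $v=0$. As $R\to\infty$ these tend to $\pi\alpha_r(\varphi(-\,\cdot),u')=\pi\alpha_r(\varphi,u')$ and $\pi\alpha_r(\psi,u)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{coupling}(iv) with $S=t$, \eqref{palm} and H\"older's inequality give $\mathcal C^K(t)=o(t^{-3})$. In \eqref{ringeq}, consider first the region $s-s'\le t/2$. There $u+u'\ge t/2$ and $s-s'\ge K$. By Lemma \ref{dom} its contribution is at most
\[
C_rK^{-2}t^{-9/8}=C_rt^{-3.025}.
\]
In the remaining region $t^3/(s-s')^3\le8$, and this ratio tends to $1$ for bounded $u,u'$. By Lemmas \ref{dom} and \ref{limit} and dominated convergence,
\[
t^3\mathcal C(t)\to\pi r^2\M_1(0)\,a_r(\varphi)\,a_r(\psi).
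\]
Finally $\pi\M_1(0)=1/\sqrt{8\pi}$.
\end{proof}

\subsection{The amplitude and Fick's coefficient at low density}
We use the following result \cite[Section 3]{LMT}. The operator $\mathcal L$ of \eqref{L} is self-adjoint in $L^2(\M)$, and for $\kappa\le1/2$ its spectral gap is at least $c\kappa$, with an absolute constant $c>0$.

\begin{propo}\label{amplitude}
Let $m\ge m_0$, and let $\chi$ solve $-\mathcal L\chi=\psi-\int\psi\M$. Then
\[
\lim_{r\to0}a_r(\psi)=a_0(\psi):=\frac1\pi\iint(V\cdot n)_+\big[\chi(V-2\kappa(V\cdot n)n)-\chi(V)\big]\M(V)\d n\d V .
\]
For the kinetic energy $\mathcal E(V)=m|V|^2/2$, as $m\to\infty$,
\[
a_0(\mathcal E)=-\frac3{2\sqrt m}\big(1+O(1/m)\big).
\]
\end{propo}

\begin{proof}
By \eqref{alpha} it suffices to find the limit of $\alpha_r(\psi,u)$ for fixed $u$. In reversed time the ball moves away from the point $rn$ until its first collision. By Lemma \ref{trans}(i) with $R=r^{-1/2}$, the indicator in $\mathbf Q_0$ therefore tends to $1$ in measure.

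Without this indicator, the gas at time $0$ is Poisson outside the ball. By \eqref{BG}, the motion on $[0,u]$ coincides with the jump process, with probability tending to $1$, until the added atom is met again. The jump process almost surely never returns to the limiting line of this atom, because its velocity after each jump has a density. So $\alpha_r(\psi,u)$ tends to the expression defining $a_0$, with $e^{u\mathcal L}\psi$ in place of $\chi$. Integrating in $u$ proves the first claim.

For the second, put $\xi=\sqrt m\,V$. Error terms are understood in $L^2(\M)$, with absolute constants. Integration in $n$ gives
\[
\mathcal L\mathcal E=m\int\big(\kappa^2|q|^3-\kappa|q|\,q\cdot V\big)\M_1(v)\d v=-\beta(|\xi|^2-3)+O(m^{-2}),\qquad\beta=\frac8{3m}\sqrt{\frac2\pi}.
\]
By the spectral gap, $\chi=(|\xi|^2-3)/(4\beta)+O(1)$. A change of variables gives $a_0(\mathcal E)=\int\chi g\M\d V$, where, with $\lambda=(1-2\kappa)^{-2}$,
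\[
g=\frac1\pi\int(V\cdot n)_+\Big[\lambda e^{-(\lambda-1)(\xi\cdot n)^2/2}-1\Big]\d n=m^{-3/2}\big(4|\xi|-|\xi|^3\big)+O(m^{-5/2}).
\]
The Gaussian means of $|\xi|$, $|\xi|^3$ and $|\xi|^5$ are $2$, $8$ and $48$ times $\sqrt{2/\pi}$. Hence $a_0(\mathcal E)=-4\sqrt{2/\pi}\,m^{-3/2}/\beta+O(m^{-3/2})$, as claimed.
\end{proof}

Increasing $m_0$ and decreasing $r_0$ if necessary, we obtain the following. Here $\mathsf D_{\mathsf{hs}}=\frac13\int V\cdot(-\mathcal L)^{-1}V\,\M\d V$ is the Fick coefficient of \cite{LMT}.

\begin{cor}\label{fick}
Let $m\ge m_0$ and $0<r\le r_0(m)$.
\begin{enumerate}[(i)]
\item The limit of $t^3\Cov(\mathcal E(V_0),\mathcal E(V_t))$ is strictly positive. If the ball starts with the velocity density $\frac23\mathcal E\M$ in the equilibrium gas, its velocity density $f(t)$ satisfies
\[
\liminf_{t\to\infty}t^3\|f(t)-\M\|_{L^2(\M^{-1})}>0 .
\]
\item One has $\E[V_0\cdot V_t]=o(t^{-3})$ and $\E|X_t|^2=6\mathsf D_rt+O(1)$, where
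\[
\mathsf D_r=\frac13\int_0^\infty\E[V_0\cdot V_t]\d t,\qquad\lim_{r\to0}\mathsf D_r=\mathsf D_{\mathsf{hs}} .
\]
\end{enumerate}
\end{cor}

\begin{proof}
In (i), $a_r(\mathcal E)\neq0$ by Proposition \ref{amplitude}, and $\int\mathcal E(f(t)-\M)\d V$ is $2/3$ times the covariance. In (ii), $a_r$ vanishes on odd functions, and $\E|X_t|^2=2\int_0^t(t-s)\E[V_0\cdot V_s]\d s$. By \eqref{quenched} and Remark \ref{L2}, $|\E[V_0\cdot V_t]|\le C(1+t)^{-9/8}$ uniformly in $r$. So the Boltzmann--Grad limit may be taken under the integral defining $\mathsf D_r$.
\end{proof}

\begin{nb}
The constant $m_0$ produced by the proof is very large, and we have not tried to reduce it. The collisions must be elastic, since we use the Gibbs measure and time reversal. The operator \eqref{L} depends only on $\kappa$, so every inelastic operator of \cite{LMT} with small $\kappa$ is nevertheless the limit of one of the systems treated here. We do not determine the exact order of the velocity autocorrelation function.
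\end{nb}

\section*{Appendix A}

We prove the two lemmas used in Section \ref{sec:ent}.

\begin{lemmeA}
Inequality \eqref{gap} holds if $m$ exceeds an absolute constant and $W$ is large enough, depending on $m$.
\end{lemmeA}

\begin{proof}
Fix $n$. Fast collisions with normals $\pm n$ change only $a=V\cdot n$. Let $\varrho$ be the Gaussian density of $a$. For $a,a'\in[-W,W]$ with $6\kappa W\le|a-a'|\le10\kappa W$, the jump from $a$ to $a'$ is a fast collision with $|v\cdot n|\le6W$. Its rate density is at least $e^{-18W^2}$. By reversibility, the one-dimensional Dirichlet form is at least
\[
ce^{-18W^2}\iint\max(\varrho(a),\varrho(a'))\,(F(a)-F(a'))^2\d a\d a',
\]
the integral being taken over these pairs.

Divide $[-W,W]$ into $O(m)$ equal intervals, of length between $0.99\kappa W$ and $\kappa W$. Two intervals whose indices differ by $8$ or $9$ are completely connected by such jumps. Join each interval to one containing $0$ as follows. Take steps of $8$ towards the centre, and then a bounded number of steps of $8$ and $9$ near the centre. At each step of this path, $\max(\varrho(a),\varrho(a'))$ is at least $e^{-W^2}$ times the value of $\varrho$ at the starting point. The Cauchy--Schwarz inequality along the paths gives a Poincar\'e inequality for $\varrho$ on $[-W,W]$, with constant $C_me^{19W^2}$.

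For any orthonormal frame, tensorize this inequality on the cube $[-W,W]^3$, which contains $\{|V|\le W\}$. Averaging over frames gives \eqref{gap}.
\end{proof}

\begin{lemmeB}
A ball of mass $m\ge1200k$ and initial velocity $U$ moves among $k$ atoms whose initial speeds are at most $|U|/100$. Then at all times $|V-U|\le|U|/100$ and the atoms have speeds at most $3|U|$. Each atom spends a time at most $14D_0/|U|$ within distance $D_0$ of the centre.
\end{lemmeB}

\begin{proof}
Conservation of energy in the frame moving with velocity $U$ gives $\sum_i|v_i-V|\le3k|U|$. Let $\rho_i=|x_i-X|$. The sum $\sum_i\dot\rho_i$ is nondecreasing between collisions. A collision with impulse $P$ increases it by at least $P(1-k/m)\ge P/2$. So the total impulse is at most $12k|U|$, and the total variation of $V$ is at most $|U|/100$. A collision of atom $i$ preserves $|v_i-V|$. This relative speed therefore stays between $0.98|U|$ and $1.02|U|$, which gives the bounds on the velocities.

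Between collisions $\ddot\rho_i=(|v_i-V|^2-\dot\rho_i^2)/\rho_i$, and the downward jumps of $\dot\rho_i$ add up to at most $|U|/100$. So the times with $\rho_i\le D_0$ and $|\dot\rho_i|\le|U|/2$ have measure at most $6D_0/|U|$. After the first time at which $\dot\rho_i\ge|U|/2$, we have $\dot\rho_i\ge|U|/4$. Before the last time at which $\dot\rho_i\le-|U|/2$, we have $\dot\rho_i\le-|U|/4$. Each of these two periods contributes at most $4D_0/|U|$.
\end{proof}

\end{document}
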